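# Testing for cliques and dense subsets with a nearly optimal number of queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a randomized algorithm that distinguishes graphs on $n$ vertices with a clique of size $\rho n$ from graphs that need at least $\epsilon n^2$ new edges to acquire one. It queries $\widetilde O(\rho^2/\epsilon^2)$ pairs of vertices. We prove that $\Omega(\rho^2/\epsilon^2)$ queries are necessary, even if they are chosen adaptively. This determines, up to logarithmic factors, the query complexity of the clique problem of Goldreich, Goldwasser and Ron, for which the previous bounds were $\widetilde O(\rho^5/\epsilon^{7/2})$ and $\Omega(\rho^3/\epsilon^2)$. The algorithm is non-adaptive. It also estimates the number of edges missing from the densest $\rho n$-subset, within any fixed relative error plus $\epsilon n^2$. For $r$-uniform hypergraphs, we show that $\rho^r/\epsilon^2$ queries and $\rho^{2r-1}/\epsilon^2$ vertices are necessary and sufficient, again up to logarithmic factors.

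## 1. Introduction and main results

**(1.1) The densest subset of a given size.** We fix an integer $r\ge2$ and consider an $r$-uniform hypergraph $G=(V,E)$ with $n$ vertices. The main case is $r=2$, when $G$ is a graph. The *density* $\sigma(S)$ of a set $S\subset V$ is the fraction of the $r$-subsets of $S$ that are edges, and $S$ is a *clique* if $\sigma(S)=1$. For an integer $r\le m\le n$, we write $\rho=m/n$ and define the *defect*

$$\xi=\xi_m(G)=\frac{m(m-1)\cdots(m-r+1)}{m^r}\Bigl(1-\max_{|S|=m}\sigma(S)\Bigr).\tag{1.1.1}$$

Thus $\xi m^r/r!$ is the least number of edges that must be added to $G$ to create a clique of size $m$.

Barvinok [Ba15] proposed to detect dense $m$-subsets by computing a partition function, and remarked that the resulting test resembles property testing [G+98]. We ask how much of $G$ one has to see in order to detect a clique or a nearly complete subset. A *query* reveals whether a given $r$-subset is an edge. A vertex is *touched* if it occurs in a query. An algorithm is *non-adaptive* if it chooses all of its queries before seeing any answer.

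Throughout, $c$, $C$ and the constants in the $O$ notation are positive and depend on $r$ alone. The notation $\widetilde O$ hides a power of $\ln(1/\epsilon)$.

**(1.2) Theorem.** *Let $0<\kappa,\eta\le1$ and let $\Lambda=\kappa^{-1}\ln(10/\rho\eta)$. There is a randomized non-adaptive algorithm which touches at most*

$$\frac{\Lambda^{O(1)}}{\rho\,\eta^2}\quad\text{vertices, makes at most}\quad\frac{\Lambda^{O(1)}}{\rho^r\eta^2}\quad\text{queries,}$$

*and returns a number $\widetilde\xi$ such that, with probability at least $0.9$,*

$$|\widetilde\xi-\xi|\ \le\ \kappa\xi+\eta .$$

For fixed $\kappa$, both bounds are optimal up to logarithmic factors.

**(1.3) Theorem.** *Let $0<\rho\le1/4$ and $0<\eta\le1/20$. Let $n$ be sufficiently large in terms of $r,\rho,\eta$, and let $m=\lceil\rho n\rceil$. Suppose that a randomized algorithm, possibly adaptive, distinguishes $\xi=0$ from $\xi\ge\eta$ with probability at least $2/3$. Then, in the worst case, it touches at least $c/(\rho\eta^2)$ vertices and makes at least*

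$$\frac{c}{\rho^2\eta^2}\ \text{ queries if } r=2,\qquad\frac{c}{\rho^r\eta^2\ln(1/\rho\eta)}\ \text{ queries if } r\ge3 .$$

**(1.4) Testing for cliques.** One says that $G$ is *$\epsilon$-far* from having an $m$-clique if at least $\epsilon n^r$ edges must be added to create one. This means that $\xi\ge r!\,\epsilon/\rho^r$. Hence for $\rho\le1/4$ and $\epsilon\le c\rho^r$, the cost of distinguishing hypergraphs with an $m$-clique from those that are $\epsilon$-far is

$$\frac{\rho^r}{\epsilon^2}\quad\text{queries}\qquad\text{and}\qquad\frac{\rho^{2r-1}}{\epsilon^2}\quad\text{vertices},$$

up to powers of $\ln(1/\epsilon)$. Adaptivity saves at most a logarithmic power.

The test is also tolerant. At an extra cost factor of $\kappa^{-O(1)}$, it accepts hypergraphs that acquire an $m$-clique after $(1-\kappa)\epsilon n^r$ edges are added. Passing to the complement gives the same results for independent sets.

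**(1.5) The idea of the algorithm.** Suppose that $r=2$ and ignore logarithmic factors. The size of a clique has to be measured with relative precision $\eta$, which takes $1/(\rho\eta^2)$ vertices. We cannot afford to query all pairs among that many vertices.

We therefore look for the dense subset inside much shorter random lists, of $1/(\rho\eta)$ vertices. A candidate found there may look better than any subset of $G$, because the lists may over-represent it. We accept a candidate only if some actual fractional $m$-subset of $G$ misses essentially no more edges than the candidate does, towards every small subset of the lists.

By the minimax theorem, this condition reduces to linear optimization. The optimum depends only on how the proportion of non-neighbors in a given weighted set is distributed among the vertices of $G$. At level $\theta$, we need this distribution with relative precision $\eta/\theta$. We show that $\theta/(\rho\eta^2)$ vertices give that precision for all weighted sets at once. Deciding whether one vertex lies below level $\theta$ takes $1/(\rho\theta)$ queries. The product of these two quantities is $1/(\rho\eta)^2$ at every level.

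**(1.6) Graphs with many dense subsets.** The algorithm of [Ba15] separates graphs without dense $m$-subsets from graphs in which a random $m$-subset is dense with probability about $e^{-\gamma\epsilon m}$, where $\epsilon$ is the gap in density. It takes $n^{O(\ln m)}$ time and requires $\gamma$ to be a small constant. For large $m$, Theorem 1.2 performs this separation for every $\gamma$, with a number of queries independent of $n$ and $m$.

**(1.7) Corollary.** *Let $r=2$, $\gamma\ge1$, $0<\epsilon\le\beta\le1$ and $256\gamma/\epsilon^2\le m\le n$. With probability at least $0.9$, one can distinguish between the following two cases:*

1. *every $m$-subset has density at most $1-\beta$;*
2. *at least an $e^{-\gamma\epsilon m}$ fraction of the $m$-subsets have density at least $1-\beta+\epsilon$.*

*The number of queries is at most $e^{O(\gamma)}(\beta/\epsilon)^{O(1)}\epsilon^{-2}\ln^{O(1)}(10/\epsilon)$.*

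If $\beta=\epsilon$, the second case says that there are many $m$-cliques. For fixed $\gamma$, the number of queries is then $\widetilde O(\epsilon^{-2})$.

**(1.8) Comparison with results in the literature.** Testing for cliques is one of the original problems of Goldreich, Goldwasser and Ron [G+98], whose test uses $\widetilde O(\rho/\epsilon^4)$ vertices. Feige, Langberg and Schechtman [F+04] improved this bound and showed that $\Omega(\rho^3/\epsilon^2)$ vertices are needed. Blais and Seth [BS23] matched that lower bound up to logarithms, using graph containers. Their test reads an induced subgraph and so makes $\widetilde O(\rho^6/\epsilon^4)$ queries.

The closest earlier work is [BS24], where Blais and Seth reduce the number of queries to $\widetilde O(\rho^5/\epsilon^{7/2})$ by querying a small sample against a larger one. To our knowledge, this was the best upper bound, and $\Omega(\rho^3/\epsilon^2)$ was the best lower bound. In terms of $\eta=\epsilon/\rho^2$, these bounds are $\rho^{-2}\eta^{-7/2}$ and $\rho^{-1}\eta^{-2}$, while the answer is $\rho^{-2}\eta^{-2}$.

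Seth [Se25] obtained a tolerant test with $\widetilde O(\rho^3/\epsilon^2)$ vertices, in which the two distances differ by a factor of order $\ln^4(1/\epsilon)$. He asked about smaller gaps, and about whether a tolerant test can save queries by not reading the whole induced subgraph. Theorem 1.2 allows any ratio greater than $1$ and shows that queries can be saved. Tolerant tests of larger polynomial complexity follow from [FR21].

For hypergraphs, the problem was studied by Langberg [La04] and by Grigorescu, Nasa and Seth [G+26], who record the optimal number of vertices as an open question. Theorems 1.2 and 1.3 answer it up to logarithms for every fixed $r$.

For the additive approximation of dense Max-Cut and related constraint satisfaction problems, the bounds of [A+03] were recently improved to $O(\epsilon^{-2})$ vertices [BK26], [BW26] and $O(\epsilon^{-4})$ queries [He26]. We do not use these results.

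Several ingredients of our proof are familiar:

- Describing a subset by a few sampled elements goes back to [G+98] and [A+99].
- Our use of the minimax theorem follows the proofs of the dense model theorem [Go10], [R+08].
- Trading the number of samples against the work per sample is the principle of multilevel Monte Carlo methods [Gi08].
- The change of measure in Lemma 3.2 is of PAC-Bayesian type [Mc99].
- Section 2.1 uses pipage rounding [AS04], and Section 5 uses the conditioning argument of [RT12].

Our results concern access to $G$. We do not compute the partition function of [Ba15] and [BD20]. The computation that follows our queries is independent of $n$, but it is not efficient.

**(1.9) Open questions.** What is the right dependence on $\kappa$ in Theorem 1.2? In particular, can $\sqrt\xi$ be estimated within an additive error $\delta$ by $\rho^{-r}\delta^{-4}$ queries, up to logarithmic factors? Can the logarithmic factors be removed?

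## 2. The algorithm

**(2.1) Fractional subsets.** Let $A(v_1,\dots,v_r)=1$ if $v_1,\dots,v_r$ are distinct and do not form an edge, and let $A(v_1,\dots,v_r)=0$ otherwise. We extend $A$ to a symmetric multilinear form on measures on $V$. For a measure $\phi$ on $V^{r-1}$, we write

$$h_\phi(v)=\sum_{u\in V^{r-1}}\phi(u)A(v,u)\qquad\text{and}\qquad A(\mu,\phi)=\sum_{v\in V}\mu(v)h_\phi(v).$$

Let $P$ be the uniform probability measure on $V$. For a list $U$ of vertices, let $P_U$ be its empirical probability measure. Let $\mathcal K$ be the polytope of probability measures $\mu$ on $V$ such that $\mu\le P/\rho$. Then

$$\xi=\min_{\mu\in\mathcal K}A(\mu,\dots,\mu).\tag{2.1.1}$$

Indeed, $A(\mu,\dots,\mu)$ is a polynomial with non-negative coefficients and degree at most $1$ in each $\mu(v)$. It is therefore concave along any line on which mass moves between two vertices. If two coordinates lie strictly between $0$ and $1/m$, we can move one of them to an endpoint without increasing the value. Hence the minimum is attained at the uniform measure on an $m$-subset, which gives (2.1.1).

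We also define

$$\Psi(\phi)=\min_{\mu\in\mathcal K}A(\mu,\phi)=\int_0^\infty\Bigl(1-\frac{P\{h_\phi\le x\}}{\rho}\Bigr)_+dx,\tag{2.1.2}$$

where $y_+=\max\{y,0\}$. The second equality holds because the minimum is attained on the $m$ vertices with the smallest values of $h_\phi$.

**(2.2) Parameters.** Let $0<\eta\le1$ and $L\ge C_0\ln(10/\rho\eta)$, where $C_0$ is a large constant depending on $r$. We choose $C_0$ so that each of the finitely many quantities of the form $C(L/\rho\eta)^C$ that occur below is at most $e^{L/2}$. We let

$$M=2^r,\qquad q=\Bigl\lceil\frac{L^6}{\rho\eta}\Bigr\rceil,\qquad s=\rho q,\qquad\theta_j=\eta\Bigl(1+\frac1L\Bigr)^j,\qquad q_j=\Bigl\lceil\frac{L^8\theta_j}{\rho\eta^2}\Bigr\rceil .$$

Thus $L^6\le s\eta\le2L^6$. Let $J$ be the least integer with $\theta_J\ge M$. Then $J\le L^2$.

**(2.3) The queries.** We sample lists $U_i=(u_{i1},\dots,u_{iq})$ for $i=1,\dots,r$, and lists $W_j$ of length $q_j$ for $0\le j<J$. All entries are independent and uniform in $V$. Different entries are treated separately even if they are the same vertex. We make two kinds of queries, with all selections independent.

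(a) We select each index tuple $(a_1,\dots,a_r)\in\{1,\dots,q\}^r$ with probability $s^{2-r}$. If it is selected, we query $A(u_{1a_1},\dots,u_{ra_r})$.

(b) For every $j$, every entry $v$ of $W_j$ and every $i$, we select each index tuple $(a_l)_{l\ne i}$ with probability $s^{2-r}\eta/\theta_j$. If it is selected, we query $A\bigl(v,(u_{la_l})_{l\ne i}\bigr)$.

The expected number of queries is

$$\frac{s^2}{\rho^r}+\sum_{j<J}q_j\,\frac{r s\eta}{\rho^{r-1}\theta_j}\ \le\ \frac{L^{17}}{\rho^r\eta^2}.\tag{2.3.1}$$

The number of sampled vertices is at most $L^{11}/(\rho\eta^2)$.

**(2.4) The output.** Let $\mathcal M_i$ be the set of measures

$$\pi_i=\frac1s\sum_{a\in I_i}\delta_{u_{ia}},\qquad\text{where}\quad I_i\subset\{1,\dots,q\}\quad\text{and}\quad|I_i|\le2s .$$

We regard the index set $I_i$ as part of the data of $\pi_i$. Every $\pi_i\in\mathcal M_i$ has mass at most $2$ and satisfies $\pi_i\le P_{U_i}/\rho$.

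A *candidate* is a tuple $\nu=(\nu_1,\dots,\nu_r)$ with $\nu_i\in\mathcal M_i$. A *test of type $i$* is a tuple $\pi=(\pi_l)_{l\ne i}$ with $\pi_l\in\mathcal M_l$, which we view as a product measure on $V^{r-1}$. A *mixed test* $\omega$ is a formal convex combination of tests, possibly of different types. Since $|\mathcal M_i|\le(q+1)^{2s}$, there are at most $e^{sL}$ candidates and at most $e^{sL}$ tests.

For a test $\pi$ of type $i$, we let $A[\nu,\pi]=A(\nu_i,\pi)$. The queries provide the following estimates.

- $\widetilde A(\pi_1,\dots,\pi_r)$ is $s^{-2}$ times the number of tuples in $I_1\times\dots\times I_r$ that were selected in (a) and gave the value $1$. We obtain $\widetilde A[\nu,\pi]$ from $\widetilde A$ as we obtained $A[\nu,\pi]$ from $A$.
- For an entry $v$ of $W_j$ and a test $\pi$ of type $i$, the number $\widetilde h_\pi(v)$ is $\theta_j/(s\eta)$ times the number of tuples in $\prod_{l\ne i}I_l$ that were selected for $v$ and $i$ in (b) and gave the value $1$.

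Given the lists, these estimates are unbiased. We extend $A[\nu,\cdot]$, $\widetilde A[\nu,\cdot]$ and $\widetilde h$ linearly to mixed tests.

Let $\widetilde F_j(\omega)$ be the fraction of the entries $v$ of $W_j$ with $\widetilde h_\omega(v)\le\theta_j$. Imitating (2.1.2), we put

$$\widetilde\Psi(\omega)=\sum_{j<J}\frac{\theta_j}{L}\Bigl(1-\frac{\widetilde F_j(\omega)}{\rho}\Bigr)_+ .$$

We call a candidate $\nu$ *admissible* if

$$\widetilde\Psi(\omega)\ \le\ \Bigl(1+\frac{20}L\Bigr)\widetilde A[\nu,\omega]+L\eta\qquad\text{for all mixed tests }\omega.\tag{2.4.1}$$

The algorithm returns the minimum $\widetilde\xi$ of $\widetilde A(\nu_1,\dots,\nu_r)$ over all admissible candidates. If there are none, it returns $1$.

The function $\widetilde\Psi$ is constant on each cell of a finite hyperplane arrangement in the simplex of mixed tests. Hence (2.4.1) can be checked by solving finitely many linear programs.

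**(2.5) Proposition.** *With probability at least $0.95$, we have*

$$|\widetilde\xi-\xi|\le\frac{C\xi}{L}+L^{2r}\eta .$$

We prove Proposition 2.5 in Section 3.

**(2.6) Proof of Theorem 1.2.** We run the algorithm with $L=C_1\Lambda$ and with $\eta L^{-2r}$ in place of $\eta$. If the constant $C_1$ is large enough, the condition of Section 2.2 holds and $C/L\le\kappa$. We abort if the number of selected queries exceeds $100$ times the bound (2.3.1). By Markov's inequality, this happens with probability at most $0.01$. The result now follows from Proposition 2.5. ∎

## 3. Proof of Proposition 2.5

We say that an event holds *with high probability* if it fails with probability at most $e^{-L/4}$. We intersect only a bounded number of such events.

**(3.1) Chernoff bounds.** Let $X$ be a sum of independent random variables with values in $[0,b]$, and let $0<\alpha\le1$. The inequalities $e^\alpha-1\le\alpha+\alpha^2$ and $1-e^{-\alpha}\ge\alpha-\alpha^2$ give

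$$\mathbf E\exp\Bigl\{\frac\alpha b\bigl(\pm(X-\mathbf EX)-\alpha\mathbf EX\bigr)\Bigr\}\le1 .$$

Consequently, for $x\ge0$,

$$\Pr\bigl(|X-\mathbf EX|>\alpha\mathbf EX+x\bigr)\le2e^{-\alpha x/b}\tag{3.1.1}$$

and

$$\mathbf E\exp\Bigl\{\frac\alpha b\bigl(|X-\mathbf EX|-\alpha\mathbf EX-x\bigr)_+\Bigr\}\le1+2e^{-\alpha x/b}.\tag{3.1.2}$$

Our first lemma says that a random list measures the level sets of all functions $h_\phi$ simultaneously. If $R$ is a probability measure on $V^{r-1}$, we call a measure $\phi$ on $V^{r-1}$ *$R$-bounded* if its mass is at most $M$ and $\phi\le e^{L/2}R$.

**(3.2) Lemma.** *Fix $R$, a set $D\subset\mathbb R^2$, and numbers $0<\theta\le M$ and $0<\alpha\le1$. For $R$-bounded measures $\phi,\psi$ and a vertex $v$, consider the rectangle*

$$B(v)=\Bigl\{(x,y):\ |x-h_\phi(v)|\le\frac{h_\phi(v)+\theta}{L},\quad|y-h_\psi(v)|\le\frac{h_\psi(v)+\theta}{L}\Bigr\}.$$

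*Let $D^-=\{v:B(v)\subset D\}$ and $D^+=\{v:B(v)\cap D\ne\emptyset\}$. Let $W$ be a list of $N$ independent uniform vertices. Then, with probability at least $1-e^{-L}$, for all $R$-bounded $\phi$ and $\psi$ we have*

$$(1-\alpha)P(D^-)\le P_W(D^+)+\Delta\qquad\text{and}\qquad P_W(D^-)\le(1+\alpha)P(D^+)+\Delta,$$

*where*

$$\Delta=\frac{L^5}{\alpha\theta N}+50e^{-L}.$$

*Proof.* Let $t=\lceil ML^3/\theta\rceil$. Then $L^5/\theta\ge2tL+L+3$. We adjoin a symbol $*$ to $V^{r-1}$ and put $A(v,*)=0$. For a sequence $Y=(y_1,\dots,y_{2t})$ in $V^{r-1}\cup\{*\}$, let

$$z_Y(v)=\frac Mt\Bigl(\sum_{k\le t}A(v,y_k),\ \sum_{k>t}A(v,y_k)\Bigr)\qquad\text{and}\qquad D_Y=\{v:z_Y(v)\in D\}.$$

We call $Y$ *bad* if

$$|P_W(D_Y)-P(D_Y)|>\alpha P(D_Y)+\frac{L^5}{\alpha\theta N}.$$

By (3.1.1), a fixed $Y$ is bad with probability at most $2e^{-L^5/\theta}$.

Let $\mathcal R$ be the law of $2t$ independent samples from $(R+\delta_*)/2$. By Markov's inequality, with probability at least $1-e^{-L}$ over $W$, the bad sequences have $\mathcal R$-measure at most $2e^{L-L^5/\theta}$. We fix such a list $W$.

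Given $\phi$ and $\psi$, we sample $y_1,\dots,y_t$ from $\phi/M$ and $y_{t+1},\dots,y_{2t}$ from $\psi/M$, independently, assigning the missing mass to $*$. The law of $Y$ is at most $e^{2tL}\mathcal R$. Hence $Y$ is bad with probability at most $2e^{-3}<1/4$.

The mean of $z_Y(v)$ is $(h_\phi(v),h_\psi(v))$. We apply (3.1.1) to each coordinate with $b=M/t\le\theta/L^3$, relative error $1/L$ and $x=\theta/L$. For each $v$, this gives

$$\Pr\bigl(z_Y(v)\notin B(v)\bigr)\le4e^{-L}.$$

Let $X_Y=\{v:z_Y(v)\notin B(v)\}$. By Markov's inequality, there is a sequence $Y$ that is not bad and for which both $P(X_Y)$ and $P_W(X_Y)$ are at most $16e^{-L}$. Since $D^-\setminus X_Y\subset D_Y\subset D^+\cup X_Y$, both inequalities follow. ∎

Next, we show that the estimates of Section 2.4 are accurate.

**(3.3) Lemma.** *With high probability, for all $\pi_i\in\mathcal M_i$ and all mixed tests $\omega$, we have*

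$$\bigl|\widetilde A(\pi_1,\dots,\pi_r)-A(\pi_1,\dots,\pi_r)\bigr|\le\frac{A(\pi_1,\dots,\pi_r)}L+\eta\tag{3.3.1}$$

*and*

$$\bigl|\widetilde\Psi(\omega)-\Psi(\omega)\bigr|\le\frac{12\,\Psi(\omega)}{L}+5\eta.\tag{3.3.2}$$

*Proof.* We condition on $U_1,\dots,U_r$. By (3.1.1) with $b=s^{-2}$, inequality (3.3.1) fails for a given tuple with probability at most $2e^{-\eta s^2/L}\le2e^{-sL^5}$. A union bound over at most $e^{sL}$ tuples proves (3.3.1).

To prove (3.3.2), we fix $j<J$ and write $\theta=\theta_j$ and $\alpha=\eta/(L\theta)$.

We first bound the error that comes from selecting the queries. For an entry $v$ of $W_j$, let

$$e_v(\omega)=\Bigl(\bigl|\widetilde h_\omega(v)-h_\omega(v)\bigr|-\frac{h_\omega(v)+\theta}{L}\Bigr)_+ ,$$

and let $a=s\eta/(L\theta)\ge L^5/\theta$. Given the lists and a test $\pi$, the variables $e_v(\pi)$ are independent. By (3.1.2) with $b=\theta/(s\eta)$, we have

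$$\mathbf E\exp\Bigl\{a\sum_ve_v(\pi)\Bigr\}\le\bigl(1+2e^{-L^4}\bigr)^{q_j}\le2 .$$

Hence, except with probability $2e^{-2sL}$, all tests satisfy $\sum_ve_v(\pi)\le3sL/a$. Each $e_v$ is a convex function of $\omega$, so the same bound holds for all mixed tests. Therefore, for every $\omega$, all but at most $3sL^2/(a\theta)\le s$ entries of $W_j$ satisfy $e_v(\omega)\le\theta/L$. For these entries,

$$h_\omega(v)\le\Bigl(1-\frac4L\Bigr)\theta\ \Longrightarrow\ \widetilde h_\omega(v)\le\theta\ \Longrightarrow\ h_\omega(v)\le\Bigl(1+\frac4L\Bigr)\theta.\tag{3.3.3}$$

We now bound the error that comes from sampling $W_j$. Let $R$ be the $(r-1)$-fold product of the average of $P_{U_1},\dots,P_{U_r}$. Every mixed test has mass at most $2^{r-1}$ and is at most $(r/\rho)^{r-1}R$, so it is $R$-bounded. We apply Lemma 3.2 to $W_j$ with $\phi=\omega$ and $\psi=0$, for each of two half-planes.

- If $D=\{x\le(1+7/L)\theta\}$, then $\{h_\omega\le(1+4/L)\theta\}\subset D^-$ and $D^+\subset\{h_\omega\le(1+10/L)\theta\}$.
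- If $D=\{x\le(1-7/L)\theta\}$, then $\{h_\omega\le(1-10/L)\theta\}\subset D^-$ and $D^+\subset\{h_\omega\le(1-4/L)\theta\}$.

By the choice of $q_j$, we have $\Delta\le2\rho\alpha$ and $s/q_j\le\rho\alpha$. Let $F(x)=P\{h_\omega\le x\}$. Combining the lemma with (3.3.3), we get

$$(1-\alpha)F\Bigl(\bigl(1-\tfrac{10}L\bigr)\theta\Bigr)-3\rho\alpha\ \le\ \widetilde F_j(\omega)\ \le\ (1+\alpha)F\Bigl(\bigl(1+\tfrac{10}L\bigr)\theta\Bigr)+3\rho\alpha .$$

In terms of the non-increasing function $d(x)=(1-F(x)/\rho)_+$, this implies

$$d\Bigl(\bigl(1+\tfrac{10}L\bigr)\theta_j\Bigr)-\frac{4\eta}{L\theta_j}\ \le\ \Bigl(1-\frac{\widetilde F_j(\omega)}\rho\Bigr)_+\ \le\ d\Bigl(\bigl(1-\tfrac{10}L\bigr)\theta_j\Bigr)+\frac{4\eta}{L\theta_j}.$$

With high probability, these inequalities hold for all $j<J$ and all $\omega$. We multiply them by $\theta_j/L=\theta_{j+1}-\theta_j$ and sum over $j$. The error terms add up to at most $4\eta J/L^2\le4\eta$.

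We have $d\le1$, and $d(x)=0$ for $x\ge M$. Comparing the sums with the integral (2.1.2), we obtain

$$\frac{\Psi(\omega)}{1+10/L}-5\eta\ \le\ \widetilde\Psi(\omega)\ \le\ \frac{1+1/L}{1-10/L}\,\Psi(\omega)+4\eta ,$$

and (3.3.2) follows. ∎

The last lemma transfers an inequality from the subsets of a list to all fractional subsets of $V$. For $1\le l\le r$, let $R_l$ be the $(r-1)$-fold product of the average of the $r$ measures $P$ and $P_{U_k}$, $k\ne l$. Note that $R_l$ is independent of $U_l$.

**(3.4) Lemma.** *With high probability, the following holds for all $l$, all $R_l$-bounded measures $\phi,\psi$ and all $\delta\ge\eta$. If*

$$A(\pi,\phi)\le A(\pi,\psi)+\delta\qquad\text{for all }\pi\in\mathcal M_l,\tag{3.4.1}$$

*then*

$$A(\mu,\phi)\le\Bigl(1+\frac{100}L\Bigr)A(\mu,\psi)+L^2\delta\qquad\text{for all }\mu\in\mathcal K.$$

*Proof.* There are at most $L$ numbers $\theta\le M$ of the form $2^k\eta$ with an integer $k\ge0$. For each of them and each $l$, we apply Lemma 3.2 with $W=U_l$, $R=R_l$, $\alpha=1/2$ and

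$$D=\bigl\{(x,y):\ x\le3\theta,\ \ y\le3\theta,\ \ x-y\ge40\theta/L\bigr\}.$$

With high probability, all of the conclusions hold.

Let $f=h_\phi$, $g=h_\psi$ and

$$S_\theta=\bigl\{v:\ \theta\le f(v)<2\theta,\ \ f(v)>(1+100/L)g(v)\bigr\}.$$

On $S_\theta$, we have $f-g\ge50\theta/L$, and the rectangle $B(v)$ has half-sides at most $3\theta/L$. Hence $S_\theta\subset D^-$. On $D^+$, we have $f,g\le4\theta$, so the half-sides are at most $5\theta/L$ and $f-g\ge30\theta/L$.

Suppose that $\theta>L\delta$, and let $y=30\theta/L>\delta$. At most $s\delta/y$ entries of $U_l$ satisfy $f-g\ge y$. Otherwise we could choose $\lfloor s\delta/y\rfloor+1\le2s$ such entries, and they would define a measure $\pi\in\mathcal M_l$ violating (3.4.1). Thus $P_{U_l}(D^+)\le\rho L\delta/(30\theta)$. For $\mu\in\mathcal K$, Lemma 3.2 now gives

$$2\theta\mu(S_\theta)\le\frac{2\theta}\rho P(S_\theta)\le\frac{4L\delta}{30}+\frac{8L^5}{s}+\frac{200\,\theta e^{-L}}\rho\le\frac{L\delta}2 .$$

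Every vertex $v$ satisfies $f(v)\le(1+100/L)g(v)$, or satisfies $f(v)<2L\delta$, or lies in some $S_\theta$ with $\theta>L\delta$. Integrating with respect to $\mu$, we obtain

$$A(\mu,\phi)\le\Bigl(1+\frac{100}L\Bigr)A(\mu,\psi)+2L\delta+\frac{L^2\delta}2 ,$$

which completes the proof. ∎

**(3.5) Proof of Proposition 2.5.** We work on the event that the conclusions of Lemmas 3.3 and 3.4 hold. By linearity, (3.3.1) also holds with $\widetilde A[\nu,\omega]$ and $A[\nu,\omega]$ in place of $\widetilde A$ and $A$.

*The upper bound on $\widetilde\xi$.* Let $S$ be an $m$-subset of the highest density, and let $\mu^*$ be the uniform probability measure on $S$. We define

$$\nu_i^*=\frac1s\sum_{a:\ u_{ia}\in S}\delta_{u_{ia}},\qquad\text{so that}\qquad\mathbf E\,\nu_i^*=\mu^* .$$

By (3.1.1), with high probability each sum has at most $2s$ terms, so that $\nu^*=(\nu_1^*,\dots,\nu_r^*)$ is a candidate.

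Fix $i$ and a tuple $u=(u_{la_l})_{l\ne i}$, and condition on the lists other than $U_i$. Then $A(\nu_i^*,u)$ is a sum of independent variables in $[0,1/s]$, with mean $A(\mu^*,u)$. By (3.1.1) and a union bound over $rq^{r-1}$ choices, with high probability

$$A(\nu^*_i,u)\ge(1-1/L)A(\mu^*,u)-\eta\qquad\text{for all such }i\text{ and }u .$$

It follows that every mixed test $\omega$ satisfies

$$(1-1/L)\Psi(\omega)\le(1-1/L)A(\mu^*,\omega)\le A[\nu^*,\omega]+M\eta .$$

Together with Lemma 3.3, this gives (2.4.1). Hence $\nu^*$ is admissible.

Let $X_i=A(\mu^*,\dots,\mu^*,\nu^*_{i+1},\dots,\nu^*_r)$, with $i$ copies of $\mu^*$. Condition on lists $U_{i+1},\dots,U_r$ for which $\nu^*_{i+1},\dots,\nu^*_r$ have mass at most $2$. Then $X_{i-1}$ is a sum of independent variables in $[0,M/s]$, with mean $X_i$. So, with high probability, $X_{i-1}\le(1+1/L)X_i+\eta$ for all $i$. Since $X_r=\xi$, inequality (3.3.1) yields

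$$\widetilde\xi\le\widetilde A(\nu_1^*,\dots,\nu_r^*)\le(1+C/L)\,\xi+C\eta.\tag{3.5.1}$$

*The lower bound on $\widetilde\xi$.* Let $\nu$ be any admissible candidate. By (2.4.1) and Lemma 3.3,

$$\max_\omega\ \min_{\mu\in\mathcal K}\Bigl(A(\mu,\omega)-\bigl(1+\tfrac{40}L\bigr)A[\nu,\omega]\Bigr)\le2L\eta .$$

The expression is affine in $\mu$ and in $\omega$, and both range over polytopes. By the minimax theorem, there is a single $\mu\in\mathcal K$ such that

$$A(\mu,\pi)\le\bigl(1+\tfrac{40}L\bigr)A(\nu_i,\pi)+2L\eta\qquad\text{for all }i\text{ and all tests }\pi\text{ of type }i.\tag{3.5.2}$$

Let $T_i=A(\nu_1,\dots,\nu_i,\mu,\dots,\mu)$. We fix $i$ and claim that for $l=r,r-1,\dots,i$, and for all $\pi_k\in\mathcal M_k$ with $i<k\le l$,

$$\begin{aligned}&A(\nu_1,\dots,\nu_{i-1},\mu,\pi_{i+1},\dots,\pi_l,\mu,\dots,\mu)\\&\qquad\le c_l\,A(\nu_1,\dots,\nu_{i-1},\nu_i,\pi_{i+1},\dots,\pi_l,\mu,\dots,\mu)+\delta_l,\end{aligned}\tag{3.5.3}$$

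where

$$c_l=\Bigl(1+\frac{40}L\Bigr)\Bigl(1+\frac{100}L\Bigr)^{r-l}\le2\qquad\text{and}\qquad\delta_l=2L^{2(r-l)+1}\eta .$$

For $l=r$, this is a case of (3.5.2). Suppose that (3.5.3) holds for some $l>i$, and fix $\pi_{i+1},\dots,\pi_{l-1}$. Let $\phi$ be the product of the $r-1$ arguments on the left other than $\pi_l$. Let $\psi$ be $c_l$ times the corresponding product on the right.

Each factor is either $\mu$ or a member of some $\mathcal M_k$ with $k<l$. Hence $\phi$ and $\psi$ have mass at most $M$ and are at most $2(r/\rho)^{r-1}R_l$, so they are $R_l$-bounded. Lemma 3.4 allows us to replace $\pi_l$ by $\mu$, which gives (3.5.3) for $l-1$.

For $l=i$, inequality (3.5.3) reads $T_{i-1}\le c_iT_i+\delta_i$. Combining these $r$ inequalities with (2.1.1) and (3.3.1), we get

$$\xi\le T_0\le(1+C/L)\,\widetilde A(\nu_1,\dots,\nu_r)+CL^{2r-1}\eta .$$

This holds for every admissible $\nu$, and in particular for the one that defines $\widetilde\xi$. Together with (3.5.1), it proves the proposition. ∎

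## 4. Proof of Theorem 1.3

**(4.1) Hiding one larger clique among many.** Let $\tau=10\eta\le1/2$. We give the vertices independent, identically distributed random sets $Y_v\subset\{1,\dots,k\}$, as follows.

- If $r=2$, we let $k=\lfloor1/(2\rho)\rfloor\ge2$, and $Y_v$ consists of one uniformly chosen element. We write $y=1/k$.
- If $r\ge3$, we let $k=\max\{1,\lfloor(100\rho)^{1-r}\rfloor\}$, and $Y_v$ contains each element independently with probability $y=2\rho$.

In both cases, $\Pr(j\in Y_v)=y$, $1/3\le\rho/y\le1/2$ and $k\ge c\rho^{1-r}$.

Independently of the sets $Y_v$, we choose independent bits $Z_{vj}$ and put

$$C_j=\{v:\ j\in Y_v,\ Z_{vj}=1\}.$$

The edges of $G$ are the $r$-sets that lie in some $C_j$. Under the hypothesis $H_0$, every bit equals $1$ with probability $z_0=(1-\tau)\rho/y$. Under the hypothesis $H_j$, where $1\le j\le k$, this probability is raised to $z_1=(1+\tau)\rho/y$ for the bits $Z_{vj}$ with that value of $j$.

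Under $H_j$, the clique $C_j$ has at least $m$ vertices with probability tending to $1$ as $n\to\infty$, and then $\xi=0$.

**(4.2) Lemma.** *Under $H_0$, we have $\xi\ge\eta$ with probability tending to $1$ as $n\to\infty$.*

*Proof.* Let $r=2$. The sets $C_j$ are disjoint, and with probability tending to $1$ they all have size at most $(1-\tau/2)m$. Then each vertex of an $m$-subset has at least $\tau m/2$ non-neighbors in that subset, so $\xi\ge\tau/2$.

Let $r\ge3$. The *type* of a vertex $v$ is the vector in $\{0,1\}^k$ that records which sets $C_j$ contain $v$. Its coordinates are independent, with mean $p=(1-\tau)\rho$. The empirical distribution of the types converges in probability to this product law $\lambda$.

An $m$-subset is described by the fraction $f(x)\in[0,1]$ that it takes of the vertices of each type $x$. By compactness, it suffices to prove the following statement. If $0\le f\le1$ and $\mathbf E_\lambda f=\rho$, then $r$ independent types with law $f\lambda/\rho$ have no common coordinate equal to $1$ with probability at least $\tau/8$. Note that $\tau/8>\eta$.

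Let $a_j$ be the probability that $x_j=1$ under $f\lambda/\rho$. Then $a_j\le p/\rho=1-\tau$, which settles the case $k=1$.

If $k>1$, then $pk^{1/(r-1)}\le0.01$. We apply Bessel's inequality to $f$ and the orthonormal functions $(x_j-p)/\sqrt{p(1-p)}$. Since $\mathbf E_\lambda f^2\le\rho$, we get

$$\sum_j(a_j-p)^2\le p/\rho\le1 .$$

Suppose that some $a_j$, say $a_1$, is at least $0.9$. By Minkowski's inequality,

$$\Bigl(\sum_{j>1}a_j^{r-1}\Bigr)^{1/(r-1)}\le0.01+\sqrt{1-0.89^2}<\frac12 .$$

The first type has $x_1=0$ with probability at least $\tau$. Independently, with probability at least $3/4$, the other $r-1$ types have no common coordinate $j>1$ equal to $1$. So the required probability is at least $3\tau/4$.

Suppose now that all $a_j<0.9$. Then

$$\Bigl(\sum_ja_j^r\Bigr)^{1/r}\le0.01+0.9^{(r-2)/r}<0.976 .$$

Hence $\sum_ja_j^r<0.93$, and the required probability is at least $0.07\ge\tau/8$. ∎

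**(4.3) Completing the proof.** Consider an algorithm as in Theorem 1.3. By Lemma 4.2, for large $n$ we can fix its random bits so that its probability of answering "$\xi=0$" under $H_j$, averaged over $j$, exceeds that under $H_0$ by at least $1/4$.

We call a pair $(v,j)$ *exposed* if some queried set $e$ contains $v$ and has $j\in Y_u$ for all $u\in e$. Let $N$ be the number of exposed pairs. All expectations below are taken under $H_0$.

The sets $Y_v$ have the same law under every hypothesis. Given them, we can answer all queries by reading only the bits $Z_{vj}$ of the exposed pairs. The relative entropy of a bit with mean $z_0$ with respect to a bit with mean $z_1$ is at most

$$\frac{(z_1-z_0)^2}{z_1(1-z_1)}\le6\tau^2 .$$

By the chain rule, the relative entropy of the answers under $H_0$ with respect to the answers under $H_j$, averaged over $j$, is at most $6\tau^2\,\mathbf EN/k$. Pinsker's inequality then gives

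$$\mathbf EN\ge\frac{k}{48\tau^2}.\tag{4.3.1}$$

*The number of vertices.* When a vertex $v$ is first touched, $Y_v$ is independent of the past and has expected size $ky\le3k\rho$. The vertex contributes at most $|Y_v|$ exposed pairs. By (4.3.1), the expected number of touched vertices is at least $c/(\rho\eta^2)$.

Now suppose that the algorithm always makes at most $T$ queries.

*The number of queries for $r=2$.* Fix $v$ and condition on all random variables except $Y_v$. Consider the fictitious run in which all queries containing $v$ are answered "no edge" and all others are answered truthfully. Let $u_1,\dots,u_d$ be the vertices queried together with $v$ in that run, in order. Let $d'=\min\{d,\lfloor k/2\rfloor\}$.

The true run agrees with the fictitious one until it queries a pair $\{v,u_i\}$ with $Y_v=Y_{u_i}$. Hence $v$ belongs to an exposed pair with probability at most $\min\{1,d/k\}\le3d'/k$.

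On the other hand, with probability at least $1/2$, the set $Y_v$ differs from each of $Y_{u_1},\dots,Y_{u_{d'}}$. The true run then makes at least $d'$ queries containing $v$. So the probability that $v$ belongs to an exposed pair is at most $6/k$ times the expected number of queries containing $v$.

Each vertex belongs to at most one exposed pair. Summing over $v$, we get $\mathbf EN\le12T/k$. By (4.3.1),

$$T\ge\frac{k^2}{576\tau^2}\ge\frac{c}{\rho^2\eta^2}.$$

*The number of queries for $r\ge3$.* We call $(v,j)$ *targeted* if some queried set $e$ contains $v$ and has $j\in Y_u$ for all $u\in e\setminus\{v\}$. Before the first such query, no answer depends on whether $j\in Y_v$. Hence the events "$(v,j)$ is targeted" and "$j\in Y_v$" are independent, and their intersection is the event that $(v,j)$ is exposed. It follows that

$$\mathbf EN\le y\,rT\,\mathbf E\ell ,$$

where $\ell$ is the largest size of $Y_{u_1}\cap\dots\cap Y_{u_{r-1}}$ over distinct touched vertices $u_1,\dots,u_{r-1}$.

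Since the vertices are exchangeable, we may assume that only the first $rT$ of them are ever touched. The size $X$ of each such intersection is binomial with mean $ky^{r-1}\le1$, so $\mathbf Ee^X\le e^2$. Consequently, $\mathbf E\ell\le(r-1)\ln(rT)+2$. By (4.3.1),

$$T\ln(rT)\ge\frac{c}{\rho^r\eta^2},$$

and the bound follows. ∎

## 5. Proof of Corollary 1.7

Let $\rho_0=e^{-40\gamma}$ and $m'=\max\{m,\lceil\rho_0n\rceil\}$. In this section, $\xi$ and $\mathcal K$ refer to subsets of size $m'$. We claim that

$$\xi\ge\beta-\epsilon/8\ \text{ in Case 1}\qquad\text{and}\qquad\xi\le\beta-\epsilon/2\ \text{ in Case 2}.\tag{5.1}$$

The corollary then follows from Theorem 1.2, applied with $\rho=m'/n\ge\rho_0$, $\kappa=\epsilon/(16\beta)$ and $\eta=\epsilon/16$.

In Case 1, averaging over $m$-subsets shows that every $m'$-subset has density at most $1-\beta$. By (1.1.1), we have $\xi\ge\beta-1/m\ge\beta-\epsilon/8$.

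In Case 2, the claim is immediate if $m'=m$. So we assume that $m<\rho_0n$, in which case $m'\le2\rho_0n$. Let $X_1,\dots,X_m$ be a random ordering of a uniformly chosen $m$-subset of density at least $1-\beta+\epsilon$. For $0\le t<m$, we define the conditional entropies and their deficits by

$$H_t=H(X_{t+1}\mid X_1,\dots,X_t)\qquad\text{and}\qquad k_t=\ln(n-t)-H_t\ge0 .$$

By the assumption of Case 2, $\sum_tk_t\le\gamma\epsilon m$. Hence there is an integer $T$ with $m/2\le T<m$ and $k_T\le3\gamma\epsilon$.

We choose $t$ uniformly from $\{0,\dots,T-1\}$ and let $\mu$ be the conditional law of $X_{t+1}$ given $X_1,\dots,X_t$. By exchangeability, $\mu$ is also the conditional law of $X_{t+2}$, and the conditional mutual information of $X_{t+1}$ and $X_{t+2}$ is $H_t-H_{t+1}$. Its average over $t$ is

$$\frac{H_0-H_T}{T}\le\frac{2(1+3\gamma\epsilon)}{m}\le\frac{\epsilon^2}{32}.$$

Since $\mathbf EA(X_{t+1},X_{t+2})\le\beta-\epsilon$, Pinsker's inequality gives

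$$\mathbf EA(\mu,\mu)\le\beta-\epsilon+\epsilon/8 .$$

Let $\lambda$ be the uniform measure on $V\setminus\{X_1,\dots,X_t\}$. The relative entropy

$$\sum_v\Bigl(\mu(v)\ln\frac{\mu(v)}{\lambda(v)}-\mu(v)+\lambda(v)\Bigr)$$

has non-negative terms, and its expectation is $T^{-1}\sum_{t<T}k_t\le2\gamma\epsilon$. If $\mu(v)>1/m'$, then $\mu(v)/\lambda(v)\ge1/(4\rho_0)$, so the term of $v$ is at least $32\gamma\mu(v)$. Hence the expected total mass of such vertices is at most $\epsilon/16$.

Moving their excess mass to other vertices produces a measure in $\mathcal K$. It increases $A(\mu,\mu)$ by at most $\epsilon/8$ in expectation. By (2.1.1), we conclude that $\xi\le\beta-3\epsilon/4$, which proves (5.1). ∎
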